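\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\C}{{\bf C}}
\newcommand{\R}{{\bf R}}
\newcommand{\nat}{{\bf N}}
\newcommand{\naaa}{{\bf n}}
\newcommand{\aaaa}{{\bf a}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cJ}{{\cal J}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cW}{{\cal W}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Ad}{{\rm Ad}}
\newcommand{\Ree}{{\rm Re}\,}
\newcommand{\ord}{{\rm ord}}
\newcommand{\supp}{{\rm supp}\,}
\newcommand{\ext}{{\rm ext}}
\newcommand{\res}{{\rm res}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\str}{{\rm str}}
\newcommand{\pr}{{\rm pr}}
\newcommand{\pa}{{\rm par}}
\newcommand{\pf}{\noindent{\it Proof:} }
\newcommand{\epf}{\hspace*{\fill}$\Box$\medskip}

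\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{kor}[prop]{Corollary}

\title{$\Gamma$-Cohomology and the Selberg Zeta Function\\ in the Presence of Cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a connected simple Lie group of real rank one with finite centre. Fix an Iwasawa decomposition $G=KAN$ and the minimal parabolic subgroup $P=MAN$. Then $X=G/K$ is a hyperbolic space with origin $o$ and boundary $\partial X=G/P$. We identify $\aaaa_\C^*$ with $\C$ so that the short root becomes $1$, and we normalize the metric of $X$ accordingly.

Let $\Gamma\subset G$ be a discrete, torsion-free, non-elementary, geometrically finite subgroup with limit set $\Lambda$. This includes all torsion-free lattices, and groups of infinite covolume with cusps of any rank. A loxodromic $\gamma\in\Gamma$ is conjugate in $G$ to some $m_\gamma a_\gamma\in MA^+$, and we put $l_\gamma=\log a_\gamma$. For $\sigma\in\hat M$ and $\Ree\lambda\gg0$ the Selberg zeta function is
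$$Z(\lambda)=\prod_{[\gamma]}\prod_{k=0}^\infty\det\left(1-e^{-(\lambda+\rho)l_\gamma}\,S^k(\Ad(m_\gamma a_\gamma)_\naaa^{-1})\otimes\sigma(m_\gamma)\right),$$
where $[\gamma]$ runs over the primitive loxodromic conjugacy classes of $\Gamma$. Let $V(\sigma_\lambda)\to\partial X$ be the bundle of the principal series. Its sections are the functions $f:G\to V_\sigma$ with $f(gman)=a^{\lambda-\rho}\sigma(m)^{-1}f(g)$.

Patterson \cite{pat} conjectured that the order of $Z$ at $\lambda$ is an Euler characteristic of the cohomology of $\Gamma$ with coefficients in the distribution sections of $V(\sigma_\lambda)$ supported on $\Lambda$. Bunke and Olbrich proved this for cocompact $\Gamma$, with hyperfunctions in \cite{bo1} and with distributions in \cite{bo2}. In \cite{bo1} they name finite covolume and more general groups as the case that lies ahead. In \cite{bo3} they treated convex cocompact subgroups of $SO(1,n)_0$ with trivial $\sigma$ and hyperfunctions, using germs of holomorphic families as coefficients. But they also showed in \cite{bo2} that the conjecture, as it stands, is false for lattices with cusps. Eisenstein series produce invariant distributions at every $\lambda$.

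In this paper we formulate the conjecture for groups with cusps and prove it. The Euler characteristic has to be taken relative to the cusp subgroups.

Fix $\lambda\in\C$. Let $\cD$ be the $\Gamma$-module of germs at $\lambda$ of holomorphic families
$$\mu\mapsto u_\mu\in C^{-\infty}(\partial X,V(\sigma_\mu)),\qquad \supp u_\mu\subset\Lambda .$$
Let $\cP\subset\Lambda$ be the set of cusps, i.e.\ of parabolic fixed points. Sums over $p$ always run over the finite set $\Gamma\backslash\cP$. For $p\in\cP$ let $\Gamma_p$ be the stabilizer and $\Omega_p=\partial X\setminus\{p\}$. Choose $\chi_p\in C_c^\infty(\Omega_p)$ whose $\Gamma_p$-translates add up to $1$ near $\Lambda\setminus\{p\}$. If $\Ree\mu>0$, then a $\Gamma_p$-invariant distribution section $u$ of $V(\sigma_\mu)$ over $\Omega_p$ with support in $\Lambda\setminus\{p\}$ has the canonical invariant extension
$$\ext_p\,u=\sum_{\gamma\in\Gamma_p}\gamma(\chi_pu)$$
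to $\partial X$. The map $\ext_p$ continues meromorphically in $\mu$. Its poles are simple, lie in $-\frac12\nat_0$, and have residues of finite rank (Proposition \ref{ext}). Let $\nu_p(\lambda)$ be the rank of the residue at $\lambda$. This number depends on $\Gamma$ only through $\Gamma_p$. The germs without mass at $p$ form the subspace
$$E_p=\{u\in\cD^{\Gamma_p}\:|\:u=\ext_p(u_{|\Omega_p})\}.$$
Restriction to the cusp subgroups defines maps
\begin{eqnarray*}
\res^0:H^0(\Gamma,\cD)&\to&\bigoplus_pH^0(\Gamma_p,\cD)/E_p,\\
\res^q:H^q(\Gamma,\cD)&\to&\bigoplus_pH^q(\Gamma_p,\cD),\qquad q\ge1 .
\end{eqnarray*}

\begin{theorem}\label{main}
The function $Z$ continues meromorphically to $\C$. For every $\lambda\in\C$ the maps $\res^q$ have finite dimensional kernel and cokernel, they are bijective for large $q$, and
\begin{equation}\label{formula}
\ord_\lambda Z=-\sum_{q\ge0}(-1)^q\left(\dim\ker\res^q-\dim{\rm coker}\,\res^q\right)-\sum_p\nu_p(\lambda).
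\end{equation}
\end{theorem}

No value of $\lambda$ is excluded, and there is no condition on $G$, on $\sigma$, or on the rank and holonomy of the cusps. If there are no cusps, the right hand side is $-\chi(\Gamma,\cD)$, as in \cite{bo3}. In general, the alternating sum is the Euler characteristic of a parabolic cohomology $H^*_\pa(\Gamma,\cD)$ defined in Subsection \ref{spar}. Passing to the Taylor polynomials $\cD_k=\cD/(\mu-\lambda)^k\cD$ gives the formula the shape proposed by Patterson.

\begin{kor}\label{patt}
For all $k\ge1$ the space $H^*_\pa(\Gamma,\cD_k)$ is finite dimensional and has Euler characteristic zero. For large $k$
$$\ord_\lambda Z+\sum_p\nu_p(\lambda)=-\sum_{q\ge0}(-1)^qq\,\dim H^q_\pa(\Gamma,\cD_k).$$
\end{kor}

For groups with cusps, spectral descriptions of the divisor of $Z$ were obtained for various lattices in \cite{gw,gp,pf} and for surfaces in \cite{bjp,dp}. The proof below uses neither these results nor a previously known continuation of $Z$. The closest cohomological result with cusps is that of Bruggeman, Lewis and Zagier \cite{blz}, who identify Maass cusp forms of cofinite Fuchsian groups with parabolic cohomology classes. Extension maps at cusps were introduced in \cite{bo4}. The condition $E_p$ is modelled on the notion of strong support on the limit set, due to Bunke and Olbrich (see the introduction of \cite{olb}).

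We compute $H^*_\pa$ on the nerve of a cover of the convex hull of $\Lambda$ by balls and horoballs. Pushing simplices towards a boundary point gives a homotopy $h$ from the identity to a chain map $T$ (Section \ref{s3}). On sections over $\partial X$ this map becomes a contracting transfer operator, and $\cH=h(1-T)^{-1}$ is a meromorphic contraction of the complex (Section \ref{s4}). We then evaluate the supertrace of $\dot\partial\cH$, where $\dot\partial$ is the $\lambda$-derivative of the boundary operator, in two ways. A fixed point formula gives $Z'/Z$ (Section \ref{s5}), and the residues are Euler characteristics (Section \ref{s6}).

Several tools are borrowed. Transfer operators for zeta functions go back to Ruelle \cite{ru} and Fried \cite{fr}. The subtraction of a Taylor polynomial at a cusp is due to Mayer \cite{ma}, and Gevrey spaces were used for dynamical traces by J\'ez\'equel \cite{je}. The view of a zeta function as the torsion of a complex follows \cite{hl,cd}. The residue computation adapts ideas of Tate \cite{ta} and Gohberg--Sigal \cite{gs}.

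\section{Cusps}

\subsection{Parabolic cohomology}\label{spar}

Let $V$ be a $\Gamma$-module with subspaces $E_p\subset V^{\Gamma_p}$ such that $\gamma E_p=E_{\gamma p}$. Choose an injective resolution $I^*$ of $V$. We define $H^*_\pa(\Gamma,V)$ to be the cohomology of the mapping fibre of
$$(I^*)^\Gamma\to\bigoplus_p(I^*)^{\Gamma_p}/E_p .$$
Thus there are exact sequences
\begin{equation}\label{les}
0\to{\rm coker}\,\res^{q-1}\to H^q_\pa(\Gamma,V)\to\ker\res^q\to0 .
\end{equation}
For $V=\cD_k$ we use the images of the subspaces $E_p\subset\cD$.

\begin{lem}\label{model}
Let $\cN$ be a finite dimensional acyclic simplicial $\Gamma$-complex. Assume that $\cP$ is part of its vertex set and that $\Gamma$ acts freely on all other simplices. Then $H^*_\pa(\Gamma,V)$ is the cohomology of
$$C^*_\pa(V)=\{c\in\Hom_\Gamma(C_*(\cN),V)\:|\:c(p)\in E_p\mbox{ for all }p\in\cP\}.$$
\end{lem}
\pf The total complex of $\Hom_\Gamma(C_*(\cN),I^*)$ is quasi-isomorphic to $(I^*)^\Gamma$. Evaluation at the cusps maps it onto $\bigoplus(I^*)^{\Gamma_p}$. So $H^*_\pa$ is the cohomology of the preimage of $\bigoplus E_p$. This preimage and its subcomplex $C^*_\pa(V)$ both map onto $\bigoplus E_p$. The kernels are $\Hom_\Gamma(F_*,I^*)$ and $\Hom_\Gamma(F_*,V)$, where $F_*=C_*(\cN)/\C[\cP]$. They are quasi-isomorphic since $F_*$ is a bounded complex of free modules. \epf

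\subsection{The push-down}\label{spush}

The test sections for $V(\sigma_\lambda)$ are the sections of $V(\tilde\sigma_{-\lambda})$, where $\tilde\sigma$ is dual to $\sigma$. By restriction to $K$ we identify them for all $\lambda$ with the sections of $\cW=V(\tilde\sigma_0)$. The action of $G$ then reads
$$(\pi_\lambda(g)f)(\xi)=e^{-\lambda\beta_\xi(go)}(\pi_0(g)f)(\xi).$$
Here $\beta_\xi$ is the Busemann function which vanishes at $o$ and decreases towards $\xi$. For a cusp $p$ we consider the push-down
$$\Pi_\lambda f=\sum_{\gamma\in\Gamma_p}\pi_\lambda(\gamma)f_{|\Omega_p}.$$

After a conjugation we have $p=eP$, $\Gamma_p\subset NM$ and $\Omega_p=NwP$, where $w$ represents the non-trivial element of the Weyl group. Regard $f$ as a section of $V(\tilde\sigma_{-\lambda})$ and put $F(n)=f(nw)$. For $\gamma=vm\in NM$ we have
\begin{eqnarray}
(\pi_\lambda(\gamma^{-1})f)(nw)&=&\tilde\sigma(w^{-1}mw)^{-1}F(v\,mnm^{-1}),\label{act}\\
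F(n)&=&|n|^{-2(\lambda+\rho)}\tilde\sigma(m(n))^{-1}f(\bar n(n)).\label{bru}
\end{eqnarray}
The second line comes from the Bruhat decomposition $nw\in\bar n(n)m(n)AN$, whose $A$-component is $|n|^2$. The functions $|n|$, $m(n)$, $\bar n(n)$ are real analytic on $N\setminus\{1\}$ and homogeneous under dilations. The degrees are $1$ for $|n|$, $0$ for $m(n)$, and $-1$ or $-2$ for the exponential coordinates of $\bar n(n)$.

Put $|\gamma|=|v|$. The number of $\gamma\in\Gamma_p$ with $|\gamma|\le R$ is $O(R^{2\rho})$. Let $D\subset\Omega_p$ be compact. Then (\ref{act}) and (\ref{bru}) show the following for large $|\gamma|$.
\begin{itemize}
\item[($*$)] The map $\gamma$ extends holomorphically to a fixed complex neighbourhood of $D$ and sends it into a ball of radius $O(|\gamma|^{-1})$ about $p$. Its factor of automorphy is holomorphic and $O(|\gamma|^{-2(\Ree\lambda+\rho)})$ there.
\end{itemize}
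In particular $\Pi_\lambda f$ converges for $\Ree\lambda>0$.

\begin{lem}\label{anal}
Let $f$ be a real analytic section, possibly depending holomorphically on $\lambda$. Then $\Pi_\lambda f$ continues meromorphically to $\C$ with values in the holomorphic sections on a complex neighbourhood of $D$. The poles are simple and lie in $-\frac12\nat_0$. The residues are real analytic on $\Omega_p$.
\end{lem}
\pf We use Auslander's generalization of Bieberbach's theorem \cite{au,ax}. It says that, after conjugation by an element of $N$, a subgroup of finite index of $\Gamma_p$ acts on a connected subgroup $\exp\naaa'\subset N$ as a lattice of left translations. We pass to a further subgroup of finite index, on which the $M$-components lie in a torus and the logarithms of the translations form an additive lattice. Replacing this lattice by its double we obtain a subgroup
$$\{\exp(u)m(u)\:|\:u\in L\},$$
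where $L\subset\naaa'$ is a lattice and $m$ is a homomorphism from the additive group $L$ into a torus of $M$. It suffices to sum over this subgroup.

Let $\naaa=\naaa_1\oplus\naaa_2$ be the root space decomposition. Write the elements of $\naaa'$ as $x+\zeta(x)+z$. Here $x$ lies in the projection of $\naaa'$ to $\naaa_1$, $z\in\naaa'\cap\naaa_2$, and $\zeta$ is linear with values in $\naaa_2$. We use $u=(x,z)$ as coordinates, with weights $1$ and $2$. If $m(u)nm(u)^{-1}=\exp(y_1+y_2)$, then the argument of $F$ in (\ref{act}) is
$$\exp\left((x+y_1)+(z+\zeta(x)+y_2+\textstyle\frac12[x,y_1])\right).$$
It differs from $\exp(x+z)$ by $O(1)$ in $\naaa_1$ and by $O(|u|)$ in $\naaa_2$. Expand $F$ into homogeneous terms by (\ref{bru}) and apply Taylor's formula at $\exp(x+z)$. Each order gains a factor $|u|^{-1}$. So, for any $j$, the summand is $O(|u|^{-2(\Ree\lambda+\rho)-j})$ plus a finite sum of terms
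$$e^{i\vartheta(u)}|u|^{-2\lambda}k(u)\,q_\lambda(n).$$
Here $\vartheta$ is a real linear form, coming from a character of the torus. The function $k$ is smooth off $0$ and homogeneous of integral degree $\le-2\rho$, and $q_\lambda$ is a polynomial on $N$ depending holomorphically on $\lambda$. The error is uniform on a complex neighbourhood of $D$, and it is summable for $\Ree\lambda>-j/2$.

Cut off $|u|^{-2\lambda}k(u)$ near $0$ and apply Poisson summation. Integration by parts shows that the Fourier transform at non-zero frequencies is entire in $\lambda$ and rapidly decreasing. The frequency zero, if it occurs, contributes the integral of $|u|^{-2\lambda}k(u)$ near infinity. This integral has at most a simple pole, at $2\lambda=\deg k+d$, where $d\le2\rho$ is the homogeneous dimension of $\naaa'$. \epf

We call a meromorphic family of operators {\em finitely meromorphic} if the coefficients of all its polar parts have finite rank.

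\begin{prop}\label{ext}
The families $\Pi_\lambda:C^\infty(\partial X,\cW)\to C^\infty(\Omega_p,\cW)$ and $\ext_p$ are finitely meromorphic on $\C$, with simple poles in $-\frac12\nat_0$. Their residues have the same rank. The distribution $\ext_pu$ is $\Gamma_p$-invariant, supported on $\Lambda$, and restricts to $u$.
\end{prop}
\pf Fix $j$. Choose analytic sections $f_i$ and functionals $\eta_i$ of the Taylor polynomial at $p$ such that $f^\flat=f-\sum\eta_i(f)f_i$ vanishes to order $j$ at $p$. Then
\begin{equation}\label{taylor}
\Pi_\lambda f=\sum_{\gamma\in\Gamma_p}\pi_\lambda(\gamma)f^\flat+\sum_i\eta_i(f)\,\Pi_\lambda f_i .
\end{equation}
By ($*$) the first sum converges in $C^\infty$ for $\Ree\lambda>-j/2$. Lemma \ref{anal} continues the second.

The map $\ext_p$ is the transpose of $\Pi_\lambda$, restricted to distributions on $\Gamma_p\backslash\Omega_p$ with support in $\Gamma_p\backslash(\Lambda\setminus\{p\})$. Here we identify the $\Gamma_p$-invariant sections for different $\lambda$ by means of the $N$-invariant trivialization over $\Omega_p$. Such distributions separate real analytic sections, so the ranks of the residues agree. The last assertions hold for $\Ree\lambda>0$ and persist under continuation. \epf

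\section{A resolution and a homotopy}\label{s3}

\subsection{The nerve}

Let $\cC\subset X$ be the closed convex hull of $\Lambda$. We use geometric finiteness in the following form \cite{bow}. There is a $\Gamma$-invariant family of open horoballs $B_p$, $p\in\cP$, with disjoint closures, such that $\Gamma$ acts cocompactly on $\cC\setminus\bigcup B_p$. Moreover $\Gamma\backslash\cP$ is finite, and $\Gamma_p$ acts cocompactly on $\Lambda\setminus\{p\}$.

Cover $\cC\setminus\bigcup B_p$ by finitely many $\Gamma$-orbits of open unit balls $B_v$. Let $\cN$ be the nerve of the resulting cover of $\cC$, oriented in a $\Gamma$-invariant way. For a simplex $s$ let $U_s$ be the intersection of $\cC$ with the balls and horoballs belonging to $s$. The cusps are vertices of $\cN$. Every other simplex has a ball among its vertices and will be called {\em free}. There are finitely many orbits of simplices, and $\Gamma$ acts freely on the free ones.

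If $W\subset\cC$ is convex and non-empty, then
$$\cN(W)=\{s\:|\:U_s\cap W\neq\emptyset\}$$
is the nerve of a cover of $W$ by relatively open convex sets. Hence $\cN(W)$ is acyclic. In particular Lemma \ref{model} applies to $\cN=\cN(\cC)$.

For $\xi\in\partial X$ we assign a position $x_s(\xi)\in X$ to each simplex $s\neq\xi$. For free $s$ it is a point of $U_s$, chosen equivariantly and independently of $\xi$. For a cusp $p$ it is the point at depth $1$ in $B_p$ on the geodesic from $p$ to $\xi$. Let $R(s,\xi,t)$ be the part after time $t$ of the ray from $x_s(\xi)$ to $\xi$. It lies in $\cC$ if $\xi\in\Lambda$.

Since the curvature is at most $-1$, there is a constant $C_0$ with the following properties.
\begin{itemize}
\item[(a)] If $y$ is within distance $C$ of a ray ending at $\xi$, then so is the ray from $y$ to $\xi$. After time $C+C_0$ it is within distance $1$.
\item[(b)] A ray from a point of $B_p$ to $\xi\neq p$ leaves $B_p$ within distance $C_0$ of $x_p(\xi)$.
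\item[(c)] If $s'\neq\xi$ is a face of $s$, then $R(s',\xi,t)$ lies in the $C_0$-neighbourhood of $R(s,\xi,t)$.
\end{itemize}
The last one follows from the first two, after enlarging $C_0$.

\subsection{Pushing towards the boundary}

We say that $s'$ is {\em $(C,t)$-ahead} of $(s,\xi)$ if $U_{s'}$ meets the closed $C$-neighbourhood of $R(s,\xi,t)$. A {\em kernel} is a $\Gamma$-invariant family of functions $A_{s's}(\xi)$, $\xi\ne s$. We view it as a family of maps $s\mapsto A(s)=\sum_{s'}A_{s's}(\xi)s'$ on chains. The boundary operator $\partial$ is a constant kernel. From now on all cut-off functions and partitions of unity are of Gevrey class $3/2$.

\begin{prop}\label{hom}
There is a constant $C$ such that for all large $t$ there are kernels $h$ and $T=T^0+T^1$, of degrees $1$ and $0$, with the following properties.
\begin{enumerate}
\item For each $s$ we have $(\partial h+h\partial)s=s-T(s)$ for $\xi$ in a neighbourhood of $\Lambda\setminus\cP$.
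\item If $\xi\in\supp h_{s's}$, then $s'$ is $(C,0)$-ahead of $(s,\xi)$. If $\xi\in\supp T^i_{s's}$, then $s'$ is $(C,t)$-ahead of $(s,\xi)$.
\item The kernels $h$ and $T^0$ have finitely many $\Gamma$-orbits of non-zero entries. These are functions of Gevrey class $3/2$ on $\partial X$, with support in $\Omega_s$ if $s$ is a cusp.
\item $T^1$ vanishes except on edges $e$ with $\partial e=v-p$, $p\in\cP$. There $T^1(e)=\varphi_e\,h(p)$, where $\varphi_e$ is a cut-off function equal to $1$ near $p$.
\end{enumerate}
\end{prop}
\pf We use induction on $\dim s$, treat one simplex in each orbit, and translate. The constant $C$ increases in each step by an amount which does not depend on $t$.

Let $\xi_0\in\Lambda$, and assume first that $\xi_0$ is not a vertex of $s$. Let $W\subset W'$ be the intersections of $\cC$ with the closed $(C+C_0)$-neighbourhoods of $R(s,\xi_0,t)$ and $R(s,\xi_0,0)$. These sets are convex. Choose chain contractions $\kappa$, $\kappa'$ of the augmented complexes of $\cN(W)$, $\cN(W')$. For $\xi$ near $\xi_0$ the chains $T(\partial s)$ and $s-h(\partial s)$ involve a fixed finite set of simplices. By induction and (c) these belong to $\cN(W)$ and $\cN(W')$, respectively. Near $\xi_0$ we put
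\begin{equation}\label{local}
T(s)=\kappa\,T(\partial s),\qquad h(s)=\kappa'\left(s-h(\partial s)-T(s)\right).
\end{equation}
If $s$ is a vertex, we take for $T(s)$ any vertex of $\cN(W)$. Wherever 1.\ holds for the proper faces of $s$, the arguments of $\kappa$ and $\kappa'$ are cycles, and so 1.\ holds for $s$. Only finitely many simplices occur in (\ref{local}). Hence 2.\ holds near $\xi_0$ with the constant $C+C_0+1$.

Now let $\xi_0=p$ be a vertex of the free simplex $s$. If $\dim s\ge2$, then the contributions of $T^1$ to $T(\partial s)$ cancel near $p$, and (\ref{local}) can be used as before. If $s=e$ is an edge with $\partial e=v-p$, then $p\in\cN(W)$. In this case we put, near $p$,
$$T^0(e)=\kappa(T(v)-p),\qquad h(e)=\kappa'(e-h(v)-T^0(e)),\qquad T(e)=T^0(e)+h(p).$$
Then $\partial h(e)+h(\partial e)=e-T(e)$ wherever 1.\ holds for $v$. If $\xi$ is close enough to $p$, the ray from $x_e$ to $\xi$ leaves $B_p$ only after time $t$. So by (b) the term $h(p)$ is $(C+C_0,t)$-ahead of $(e,\xi)$.

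Conditions 1.\ and 2.\ are preserved by convex combinations. For free $s$ we glue the local solutions with a finite partition of unity near $\Lambda$. If $s$ has a cusp vertex $p$, we arrange that only the function attached to $\xi_0=p$ has $p$ in its support. For an edge this function is $\varphi_e$. For $s=p$ we use a $\Gamma_p$-equivariant partition of unity near $\Lambda\setminus\{p\}$ with finitely many orbits. As $t$ is large, $p$ does not occur in $T(p)$. This gives 3.\ and 4. \epf

We enlarge $C$, independently of $t$. Then (a), (b), (c) imply for $\xi\neq s,s'$ that
\begin{equation}\label{ahead}
\begin{array}{lcl}
\xi\in\supp \partial_{s's}\cup\supp h_{s's}&\Rightarrow&d(x_{s'}(\xi),R(s,\xi,0))\le C,\\
\xi\in\supp T_{s's}&\Rightarrow&d(x_{s'}(\xi),R(s,\xi,t))\le C.
\end{array}
\end{equation}

\section{Transfer operators}\label{s4}

\subsection{Branches}

Let $\cM$ be the quotient by $\Gamma$ of the set of pairs $(s,\xi)$ with $\xi\neq s$. It is a finite disjoint union of copies of $\partial X$ and of the manifolds $\Gamma_p\backslash\Omega_p$, and it is graded by $\dim s$. The pairs with $\xi\in\Lambda$ form a compact subset $\Lambda_\cM$. The bundle $\cW$ descends to $\cM$. Its sections are the families $f=(f_s)$ with $f_{\gamma s}=\pi_0(\gamma)f_s$.

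Fix a compact, smoothly bounded neighbourhood $\cM_0$ of $\Lambda_\cM$. Let $\chi$ be a cut-off function with support in its interior and equal to $1$ near $\Lambda_\cM$. Put
$$\ell_{s's}(\xi)=\beta_\xi(x_s(\xi))-\beta_\xi(x_{s'}(\xi)).$$
For $A=\partial,h,T$ and $\Ree\lambda\gg0$ we define operators on sections over $\cM_0$ by
\begin{equation}\label{op}
(A_\lambda f)_{s'}=\chi\sum_sA_{s's}\,e^{-\lambda\ell_{s's}}\,\chi f_s .
\end{equation}
The substitution $f_s\mapsto e^{-\lambda\beta(x_s)}f_s$ turns $\pi_0$-equivariant families into $\pi_\lambda$-equivariant ones and removes the exponential from (\ref{op}).

Cover $\cM_0$ by finitely many analytic charts, lifted to pairs $(s,\xi)$ for which $x_s(\xi)$ is at bounded distance from $o$. By means of a partition of unity, $A_\lambda$ becomes a sum of {\em branches}
$$f\mapsto\varphi\,e^{-\lambda\ell}\,\pi_0(\gamma^{-1})f,\qquad\gamma\in\Gamma .$$
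Here $f$ is read in one chart, the result in another, and $\varphi$ has compact support. For a branch we denote by $\psi$ the map $\xi\mapsto\gamma\xi$, and we put $r=d(o,\gamma o)$.

\begin{lem}\label{branch}
\begin{enumerate}
\item There are $C_1,\epsilon>0$, independent of $t$, such that every branch of $\partial_\lambda$, $h_\lambda$, $T_\lambda$ satisfies $|\ell-r|\le C_1$ on $\supp\varphi$ and $\|d\psi\|\le C_1e^{-r}$ on the $\epsilon$-neighbourhood of $\supp\varphi$. For the branches of $T_\lambda$ we have $r\ge t-C_1$.
\item $h_\lambda$ is a finite sum of branches. For any $R$, each of $\partial_\lambda$, $T_\lambda$ is a finite sum of branches and of operators $B'_\lambda\Pi'_\lambda B_\lambda$. Here $B_\lambda,B'_\lambda$ are finite sums of branches which do not depend on $R$, and $\Pi'_\lambda$ is the part $|\gamma|>R$ of the push-down at some cusp.
\end{enumerate}
\end{lem}
\pf By (\ref{ahead}) the origin is at bounded distance from the ray from $\gamma^{-1}o$ to $\xi\in\supp\varphi$. This gives the bounds on $\ell$ and $r$. Write $\gamma=kak'$ with $a\in A^+$. If $r$ is large, then $k'\xi$ stays in a fixed compact subset of the open cell $\bar NP/P$, on which $a$ acts by a dilation with derivative at most $e^{-r}$. This proves 1.

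By Proposition \ref{hom} an infinite sum can arise in (\ref{op}) only from a $\Gamma_p$-orbit of entries with target $s'=p$, or from $T^1$. In both cases the sum over $\Gamma_p$ has the form
$$\sum_\gamma e^{-\lambda\beta(\gamma x_s)}\pi_0(\gamma)f'=\Pi_\lambda\left(e^{-\lambda\beta(x_s)}f'\right),$$
where $f'$ is the product of $f_s$ with a cut-off function. In the case of $T^1$ it is followed by branches of $h_\lambda$. \epf

We shrink $\cM_0$ so that it lies within distance $\epsilon$ of $\Lambda_\cM$. By Proposition \ref{ext} the operators $\partial_\lambda,h_\lambda,T_\lambda$ are finitely meromorphic on $C^\infty(\cM_0)$. (We drop the bundle from the notation.)

\subsection{Gevrey spaces and traces}

For $a>0$ let $\cG_a$ be the Banach space of sections over $\cM_0$ with
$$\|f\|_a=\sup_{\alpha}\ \sup|\partial^\alpha f|\,\frac{a^{|\alpha|}}{|\alpha|!^2}<\infty$$
in our charts. We use the same norms on $\partial X$. Multiplication by a function of Gevrey class $3/2$ is bounded on each $\cG_a$, and $\cG_a$ is dense in $C^\infty(\cM_0)$.

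\begin{lem}\label{gev}
\begin{enumerate}
\item There is $c>0$ such that a branch with $\|d\psi\|\le\theta$ on $\supp\varphi$ is bounded from $\cG_a$ to $\cG_b$ whenever $b\le ca/\theta$.
\item Given $a,b>0$, for large $R$ the family $B'_\lambda\Pi'_\lambda B_\lambda:\cG_a\to\cG_b$ is finitely meromorphic on $\C$. For $\Ree\lambda\gg0$ its expansion into branches converges in norm.
\item There is $a_1>1$ with the following property. A bounded operator $A:\cG_1\to\cG_{a_1}$ whose values are supported in $\supp\chi$ is compact on $\cG_1$. On these operators there is a norm-continuous linear functional $\Tr$ which is the usual trace on operators of finite rank. If such an $A$ is a branch with $\|d\psi\|<1$, then
\begin{equation}\label{ab}
\Tr A=\sum_{\psi(y)=y}\frac{\varphi(y)e^{-\lambda\ell(y)}\,\tr(\pi_0(\gamma^{-1})_y)}{\det(1-d\psi(y))}.
\end{equation}
\end{enumerate}
\end{lem}
\pf 1. Let $\psi$ be holomorphic with derivative at most $2\theta$ on a complex neighbourhood of $\supp\varphi$. Then the Taylor series of $\psi(x+y)-\psi(x)$ is majorized by $C\theta Y/(1-Y/\delta)$, where $Y=\sum y_i$, $C$ depends only on the charts, and $\delta$ on the size of the neighbourhood. Composing majorants we find for $|\alpha|=k\ge1$
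$$|\partial^\alpha(f\circ\psi)|\le\|f\|_a\,k!\sum_{i=1}^k\binom{k-1}{i-1}\,i!\left(\frac{C\theta}{a}\right)^i\delta^{i-k}\le\|f\|_a\,k!^2\left(\frac{2C\theta}{a}\right)^ke^{a/(C\theta\delta)} .$$
Here we used $i!/k!\le1/(k-i)!$. The bound is uniform in $\psi$ for fixed $\theta$ and $\delta$.

2. By 1.\ it suffices to treat $\Pi'_\lambda$, followed by a cut-off. We use (\ref{taylor}). The sections $\Pi'_\lambda f_i$ are analytic and so lie in every $\cG_b$. In a chart centred at $p$ write the map $\gamma$ as $\tau\psi_1$, with the scalar $\tau=R/|\gamma|\le1$. By ($*$) the maps $\psi_1$ are holomorphic on a fixed neighbourhood and have derivative $O(1/R)$. Since $f^\flat$ vanishes to order $j$ at $p$, we have $\|f^\flat(\tau\,\cdot)\|_a\le C_j\tau^j\|f\|_a$. By 1., for large $R$, the term of $\gamma$ has norm $O(|\gamma|^{-2(\Ree\lambda+\rho)-j})$ from $\cG_a$ to $\cG_b$. This is summable for $\Ree\lambda>-j/2$.

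3. Choose cut-off functions $\chi_i$ with $\sum\chi_i^2=1$ on $\supp\chi$, each supported in a small cube of a chart. Place the cubes in a torus and expand $\chi_if$ in a Fourier series, using a local frame. This gives
$$f=\sum_{i,k}\langle\chi_if,e_k\rangle\,\chi_ie_k,\qquad|\langle\chi_if,e_k\rangle|\le C_a\|f\|_ae^{-c\sqrt{a|k|}},\qquad\|\chi_ie_k\|_1\le Ce^{C\sqrt{|k|}} .$$
For large $a=a_1$ the series converges absolutely in $\cG_1$, which proves compactness. Put $\Tr A=\sum_{i,k}\langle\chi_iA(\chi_ie_k),e_k\rangle$. This is norm-continuous and agrees with the trace on operators of rank one. For a branch we obtain sums of the form $\sum_k\int u(x)e^{ik\cdot(\psi(x)-x)}dx$. Near the zeros of $\psi(x)-x$ this map is a local diffeomorphism, and Fourier inversion gives (\ref{ab}). \epf

We now fix $t$. By Lemmas \ref{branch} and \ref{gev} there is $b\ge a_1$, independent of $t$, such that $\dot\partial_\lambda h_\lambda$ is finitely meromorphic from $\cG_b$ to $\cG_{a_1}$. Here $\dot\partial_\lambda=d\partial_\lambda/d\lambda$ belongs to the kernel $\dot\partial_{s's}=-\ell_{s's}\partial_{s's}$. We take $t\ge C+C_0+1$ so large that the following holds.
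\begin{itemize}
\item $T_\lambda$ is finitely meromorphic from $\cG_1$ to $\cG_b$.
\item The branches of $T_\lambda$ satisfy $r\ge1$, $r/2\le\ell\le2r$, and $\|d\psi\|\le e^{-r/2}$ on the $\epsilon$-neighbourhood of $\supp\varphi$.
\item The branches of $\dot\partial_\lambda h_\lambda T_\lambda^n$, $n\ge1$, satisfy $\|d\psi\|\le1/2$.
\end{itemize}

\subsection{The contraction}

Let $\cF\subset C^\infty(\cM_0)$ be the space of sections which vanish to infinite order on $\Lambda_\cM$. Put $\cJ=C^\infty(\cM_0)/\cF$. On $\cF$ the operators $\partial_\lambda,h_\lambda,T_\lambda$ are given by convergent sums for all $\lambda$, since the functionals $\eta_i$ in (\ref{taylor}) vanish there. So they are entire on $\cF$ and preserve it.

\begin{prop}\label{inv}
The family $(1-T_\lambda)^{-1}$ is finitely meromorphic on $\C$, both on $\cG_1$ and on $C^\infty(\cM_0)$. For $\Ree\lambda\gg0$ it is given on $\cG_1$ by the Neumann series. It preserves $\cF$ and has no poles on $\cF$.
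\end{prop}
\pf Let $c_\varphi$ be the supremum of the norm of $\varphi\,\pi_0(\gamma^{-1})$ on the fibres, and put
$$\omega(y)=\sum_{{\rm branches\ of}\ T}c_\varphi\,e^{-yr}.$$
The groups $\Gamma_p$ have polynomial growth in $|\gamma|$, and $r=2\log|\gamma|+O(1)$ for the corresponding branches. Hence $\omega(y)\to0$ as $y\to\infty$. In particular $T_\lambda$ has norm at most $\omega(\Ree\lambda/2)<1$ on continuous sections if $\Ree\lambda\gg0$.

We use the following theorem \cite{gs}. Let a finitely meromorphic family of operators on a Banach space be given over a connected domain. If it is invertible at one point and the constant terms of all its Laurent expansions are Fredholm, then its inverse is finitely meromorphic.

On $\cG_1$ the Laurent coefficients of $T_\lambda$ are compact. For $\Ree\lambda\gg0$ its eigenvalues have modulus less than $1$, by the estimate above. This proves the assertions about $\cG_1$.

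Next fix a wide strip $|\Ree\lambda|<x$, and use (\ref{taylor}) with $j>2x$. For $m>j$ the chain rule gives
$$\|T_\lambda f\|_{C^m}\le\omega(m/2-2x)\|f\|_{C^m}+C_{m,\lambda}\|f\|_{C^{m-1}} .$$
At a pole the same holds for the constant Laurent coefficient. For large $m$ the first factor is less than $1$. Then $1-zT_\lambda$ is semi-Fredholm on $C^m$ for all $|z|\le1$, and hence Fredholm of index zero. If $\Ree\lambda$ is large it is also injective, so that $T_\lambda$ has spectral radius less than $1$ on $C^m$. The theorem applies on $C^m$ over the strip. The inverses on $\cG_1$ and on the various $C^m$ agree for large $\Ree\lambda$, and therefore everywhere. Since $x$ and $m$ are arbitrarily large, we obtain the assertion about $C^\infty$.

Finally let $f\in\cF$. Each branch of $T_\lambda$ preserves $\Lambda_\cM$, and so reduces the distance to $\Lambda_\cM$ by the factor $e^{-r/2}$. Thus for every $j$
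$$\|T_\lambda^nf\|_{C^0}\le C_j\,\omega(j/2-2|\Ree\lambda|)^n .$$
So the Neumann series converges in $C^0$ for all $\lambda$, and $(1-T_\lambda)^{-1}f$ is entire. Its derivatives of order $\le m$ vanish on $\Lambda_\cM$ on an open set of $\lambda$ where the series converges in $C^m$. Hence they vanish for all $\lambda$. \epf

Put $\cH_\lambda=h_\lambda(1-T_\lambda)^{-1}$.

\begin{kor}\label{contr}
On $\cJ$ we have $\partial_\lambda^2=0$ and $\partial_\lambda\cH_\lambda+\cH_\lambda\partial_\lambda=1$.
\end{kor}
\pf For $\Ree\lambda\gg0$ the sums in (\ref{op}) converge absolutely with all derivatives. So Proposition \ref{hom} gives $\partial_\lambda^2=0$ and $\partial_\lambda h_\lambda+h_\lambda\partial_\lambda=1-T_\lambda$ on jets at the points of $\Lambda\setminus\cP$. These points are dense in $\Lambda$, since $\Lambda$ is perfect and $\cP$ is countable. Thus both identities hold on $\cJ$, and by continuation for all $\lambda$. They imply that $T_\lambda$ commutes with $\partial_\lambda$. \epf

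\section{The trace formula}\label{s5}

\subsection{The contribution of a closed geodesic}

Let $\gamma\in\Gamma$ be primitive and loxodromic, with attracting fixed point $\xi\in\Lambda\setminus\cP$. In this subsection all kernels and positions are evaluated at $\xi$. The positions $x_s$ form a locally finite family in $X$, and $\gamma$ acts freely on the set of all simplices.

We call a $\gamma$-invariant matrix $(A_{s's})$ {\em admissible} if there is a constant $C'$ such that $x_{s'}$ lies within distance $C'$ of $R(s,\xi,0)$ whenever $A_{s's}\neq0$. Each entry of a product of admissible matrices is a finite sum, and the product is admissible. By (\ref{ahead}), property (a) and the choice of $t$, all powers $T^n$ are admissible with the constant $C+1$. Their entries move forward by an amount which tends to infinity with $n$. Hence $\cH=\sum_{n\ge0}hT^n$ is admissible, and $\partial\cH+\cH\partial=1$.

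For $k\ge1$ put
$$\str_k(A)=\sum_{s\ {\rm mod}\ \gamma}(-1)^{\dim s}A_{\gamma^ks,s}.$$
For admissible $A$ only those $s$ contribute for which $x_s$ lies within a distance $D(C',k)$ of the axis of $\gamma$. Indeed, the ray from $x_s$ approaches the axis at unit speed up to a bounded error, whereas $\gamma^kx_s$ is as far from the axis as $x_s$. If $x_s$ is far from the axis, this forces $\gamma^kx_s$ to be at bounded distance from $x_s$. But the displacement of $\gamma^k$ tends to infinity away from the axis. Thus $\str_k$ is a finite sum, and it vanishes on supercommutators of admissible matrices.

\begin{lem}\label{index}
We have $\str_k(\dot\partial\cH)=l_\gamma$ for all $k\ge1$.
\end{lem}
\pf Let $\beta$ be the diagonal matrix with entries $\beta_\xi(x_s)$. Then $\dot\partial=[\beta,\partial]$, and so $\dot\partial\partial+\partial\dot\partial=0$. If $\cH'$ is another admissible contraction, then $\cH'-\cH=[\partial,\cH\cH']$. It follows that
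$$\str_k(\dot\partial\cH')-\str_k(\dot\partial\cH)=\str_k\left((\dot\partial\partial+\partial\dot\partial)\cH\cH'\right)=0 .$$

Let $W_0$ be the intersection of $\cC$ with the closed $D$-neighbourhood of the axis. Repeat the construction (\ref{local}) at the single point $\xi$, equivariantly for $\gamma$, but intersect $W$ and $W'$ with $W_0$ whenever $s\in\cN(W_0)$. This is possible because the ray from a point of $U_s\cap W_0$ to $\xi$ stays in $W_0$. It runs at bounded distance from $R(s,\xi,0)$, from the start if $s$ is free, and by (b) from its exit point if $s$ is a cusp. We obtain an admissible contraction $\cH'$ which preserves $\cN(W_0)$ and whose constant does not depend on $D$. For large $D$ we may therefore compute $\str_k(\dot\partial\cH')$ on $\cN(W_0)$.

Let $\tau$ denote the action of $\gamma$. The chains of $\cN(W_0)$ form a finite free resolution of $\C$ over $\C[\tau,\tau^{-1}]$, and $\cH'$ is a contraction of this complex over $\C((\tau))$. We need the coefficient of $\tau^k$ in $\str(\dot\partial\cH')$. Choose one simplex in each orbit as a basis. Since $\beta_\xi(\gamma x)=\beta_\xi(x)-l_\gamma$, we have
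$$\dot\partial=[\beta^0,\partial]-l_\gamma\,\tau\frac{d\partial}{d\tau}$$
with a constant diagonal matrix $\beta^0$. The first term contributes the constant $\str\,\beta^0$.

The expression $\str(\tau\frac{d\partial}{d\tau}\cH')$ does not depend on the contraction, by the argument above. A change of basis over $\C[\tau,\tau^{-1}]$ alters it by a constant, because the units of this ring are monomials. The ring is a principal ideal domain. So the complex is isomorphic to the sum of the map $1-\tau$ from degree $1$ to degree $0$ and of identity maps. Hence
$$\str(\dot\partial\cH')=l_\gamma\frac{\tau}{1-\tau}+{\rm const}. $$
\epf

\subsection{The logarithm of the zeta function}

For a finitely meromorphic family on a graded space, the {\em polar supertrace} at a point is obtained by taking the supertrace of each coefficient of the polar part.

\begin{prop}\label{trace}
The function $Z'/Z$ continues meromorphically to $\C$. At each point its polar part is the polar supertrace of $\dot\partial_\lambda\cH_\lambda$ on $\cJ$.
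\end{prop}
\pf By Lemmas \ref{branch} and \ref{gev} we can write $\dot\partial_\lambda h_\lambda=A_\lambda+A'_\lambda$. Here $A_\lambda$ is a finite sum of branches, and $A'_\lambda:\cG_1\to\cG_{a_1}$ is finitely meromorphic and consists of branches with $\|d\psi\|\le1/2$. Then
$$\dot\partial_\lambda\cH_\lambda=A_\lambda+A''_\lambda,\qquad A''_\lambda=A'_\lambda+\dot\partial_\lambda h_\lambda T_\lambda(1-T_\lambda)^{-1}.$$
By Proposition \ref{inv} the family $A''_\lambda:\cG_1\to\cG_{a_1}$ is finitely meromorphic. Let $\Theta(\lambda)$ be the alternating sum, over the degrees, of $\Tr A''_\lambda$. This is a meromorphic function on $\C$.

Since $A_\lambda$ is entire, the polar parts of $\Theta$ are the polar supertraces of $\dot\partial_\lambda\cH_\lambda$ on $\cG_1$. The coefficients of the polar parts have finite rank, and $\cG_1$ is dense in $C^\infty(\cM_0)$. So they have the same traces on both spaces. They vanish on $\cF$ by Proposition \ref{inv}, and hence they have the same traces on $\cJ$.

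For $\Ree\lambda\gg0$ we expand $A''_\lambda$ into branches and apply (\ref{ab}). The resulting series converges absolutely, as $\omega(\Ree\lambda/2)<1$. A fixed point in $\cM$ corresponds to a $\Gamma$-orbit of triples $(s,\xi,\gamma)$ with $\gamma\xi=\xi$, and it involves the entry $(\gamma s,s)$ of the kernel. As the branch is contracting, $\gamma$ is loxodromic and $\xi$ is its attracting fixed point. In particular $\xi\in\Lambda$, so that $\chi=1$ at all points involved. Moreover $\ell_{\gamma s,s}(\xi)=l_\gamma$, and $\pi_0(\gamma^{-1})$ acts on the fibre with trace $e^{-\rho l_\gamma}\tr\,\sigma(m_\gamma)$. Thus the fixed point contributes the entry of the kernel times
$$w_\lambda(\gamma)=\frac{e^{-(\lambda+\rho)l_\gamma}\,\tr\,\sigma(m_\gamma)}{\det(1-\Ad(m_\gamma a_\gamma)^{-1}_\naaa)} .$$

Let $\Theta_0(\lambda)$ be the sum of the same expressions over the attracting fixed points of loxodromic elements in the branches of $A_\lambda$. It is a finite sum, hence entire. The centralizer of a power of a primitive loxodromic $\gamma$ is generated by $\gamma$. Therefore Lemma \ref{index} gives
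$$\Theta(\lambda)+\Theta_0(\lambda)=\sum_{[\gamma]\ {\rm prim.}}\sum_{k\ge1}w_\lambda(\gamma^k)\,\str_k(\dot\partial\cH)=\sum_{[\gamma]\ {\rm prim.}}\sum_{k\ge1}l_\gamma w_\lambda(\gamma^k)=\frac{Z'(\lambda)}{Z(\lambda)} .$$
\epf

\section{The divisor}\label{s6}

\subsection{Residues and Euler characteristics}

Let $C^*$ be a complete locally convex space with a finite grading. We write $\cO C^*$ for the germs at $z=0$ of holomorphic functions with values in $C^*$.

\begin{lem}\label{tate}
Let $d_z$ be a holomorphic family of differentials on $C^*$. Let $H_z$ be a finitely meromorphic family of degree $-1$ with $dH+Hd=1$. Then $\cO C^*$ has finite dimensional cohomology, and the polar supertrace of $H\dot d$ at $0$ is $-\chi(\cO C^*)/z$.
\end{lem}
\pf Let $Y^*$ be the complex of meromorphic germs modulo holomorphic germs, identified with the space of polar parts. The complex of meromorphic germs is contracted by $H$. So $H^q(Y^*)\cong H^{q+1}(\cO C^*)$.

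Let $\pr_-$ and $\pr_+$ be the projections onto the polar and the holomorphic part. For $j\ge0$ put $A=z^jH$. Since $\pr_-d\,\pr_+=0$, we have on $Y^*$
$$(\pr_-d)(\pr_-A)+(\pr_-A)(\pr_-d)=\pr_-z^j-K_j,\qquad K_j=\pr_-A\,\pr_+d .$$
Thus $K_j$ is a chain map homotopic to multiplication by $z^j$. It has finite rank because the polar part of $A$ does. Taking $j=0$ we see that the cohomology is finite dimensional. By the Hopf trace formula $\str\,K_0=\chi(Y^*)=-\chi(\cO C^*)$. For $j\ge1$ we get $\str\,K_j=0$, as $z$ acts nilpotently on the cohomology.

Write $A=\sum A_mz^m$ and $d=\sum d_mz^m$. The diagonal block of $K_j$ on $z^{-i}C^*$ is $\sum_{m\ge i}A_{-m}d_m$. Hence
$$\str\,K_j=\sum_{m\ge1}m\,\str(A_{-m}d_m)=\str\,{\rm Res}_{z=0}(z^jH\dot d).$$
\epf

\subsection{Proof of the Patterson conjecture with cusps}

We first prove Theorem \ref{main}. Fix $\lambda$ and put $z=\mu-\lambda$. The dual $C^*$ of $\cJ$ is the space of distribution sections over $\cM$ supported on $\Lambda_\cM$ (see \cite{ho}, Thm.\ 2.3.3). Let $d_z$ and $H_z$ be the transposes of $\partial_\mu$ and $\cH_\mu$. They satisfy $dH+Hd=1$ by Corollary \ref{contr}. By Proposition \ref{trace} the polar supertrace of $H\dot d$ is the polar part of $Z'/Z$.

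Multiply the component at each simplex $s$ by $e^{\mu\beta(x_s)}$. Then an element of $\cO C^*$ becomes an equivariant cochain $c$ on $\cN$. Its value on a free simplex lies in $\cD$. Its value $c(p)$ at a cusp is a germ of $\Gamma_p$-invariant distributions on $\Omega_p$ supported on $\Lambda\setminus\{p\}$. The operator $d$ is the simplicial coboundary, with $c(p)$ replaced by $\ext_p\,c(p)$. Consequently $C^*_\pa(\cD)$ is the subcomplex of those $c\in\cO C^*$ for which all $\ext_p\,c(p)$ are holomorphic.

The poles of the maps $\ext_p$ are simple. Let $Q$ be a continuous projection on the cusp components of $C^0$ whose kernel is the kernel of their residues. Extend it by zero to $C^*$. Its rank is $\nu=\sum_p\nu_p(\lambda)$. Put
$$g=1-Q+zQ,\qquad d'=g^{-1}dg,\qquad H'=g^{-1}Hg .$$
Then $d'$ is holomorphic, and $g$ is an isomorphism from $(\cO C^*,d')$ onto $C^*_\pa(\cD)$. Since $Hd=1$ on $C^0$, we have
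$$H'\dot d'=g^{-1}H\dot d\,g+Q/z .$$
The polar supertrace is unchanged under conjugation by $g$, as one sees by comparing Laurent coefficients. Lemmas \ref{model} and \ref{tate} now show that $H^*_\pa(\Gamma,\cD)$ is finite dimensional, and that the polar part of $Z'/Z$ at $\lambda$ is
$$\frac{-\chi(H^*_\pa(\Gamma,\cD))-\nu}{\mu-\lambda}.$$
Thus all poles of $Z'/Z$ are simple, with integral residues. It follows that $Z$ continues meromorphically to $\C$ and that
\begin{equation}\label{final}
\ord_\lambda Z=-\chi(H^*_\pa(\Gamma,\cD))-\sum_p\nu_p(\lambda).
\end{equation}
As $H^q_\pa$ vanishes for $q>\dim\cN$, the sequences (\ref{les}) give the assertions about $\res^q$ and turn (\ref{final}) into (\ref{formula}). This proves Theorem \ref{main}. \epf

We turn to Corollary \ref{patt}. We have $E_p\cap z^k\cD=z^kE_p$. Hence there is an exact sequence
$$0\to C^*_\pa(\cD)\stackrel{z^k}{\longrightarrow}C^*_\pa(\cD)\to C^*_\pa(\cD_k)\to0 .$$
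So $H^*_\pa(\Gamma,\cD_k)$ is finite dimensional with Euler characteristic zero. Put $b_q=\dim H^q_\pa(\Gamma,\cD)$, and note that $b_0=0$. For large $k$ the element $z^k$ annihilates $H^*_\pa(\Gamma,\cD)$, and then $\dim H^q_\pa(\Gamma,\cD_k)=b_q+b_{q+1}$. Since
$$\sum_q(-1)^qq\,(b_q+b_{q+1})=\sum_q(-1)^qb_q,$$
the corollary follows from (\ref{final}). \epf

\subsection{An example}

Let $G=PSL(2,\R)$, let $\sigma$ be trivial, and let $\Gamma_p$ be generated by $x\mapsto x+1$. A test section corresponds to a function with an expansion $F(x)\sim|x|^{-2\lambda-1}\sum_{j\ge0}c_jx^{-j}$ at infinity. The non-constant Fourier modes of $\sum_nF(x+n)$ are entire in $\lambda$. The constant mode $\int F$ has a pole at $\lambda=-j/2$ for each even $j$, with residue proportional to $c_j$. So $\nu_p(\lambda)=1$ for $\lambda\in-\nat_0$, and $\nu_p(\lambda)=0$ otherwise.

For a surface with $n_c$ cusps, the last term of (\ref{formula}) is therefore the divisor of the $n_c$-th power of Euler's gamma function. In the usual variable $s=\lambda+\frac12$ this is the factor $\Gamma(s-\frac12)^{n_c}$ in the factorization of Borthwick, Judge and Perry \cite{bjp}. The rest of the divisor, resonances and topological zeros alike, is given by $-\chi(H^*_\pa(\Gamma,\cD))$.

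\end{document}
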